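\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\Var}{{\mathcal V}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\Res}{Res}
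\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Id}{{\rm Id}}

\begin{document}

\title{Computing real points on singular algebraic sets\\ in almost optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider an arbitrary system of polynomials of degree $d$ in $N$ variables with
$\tau$-bit integer coefficients. We give a randomized algorithm that computes, exactly, a
point on every connected component of its real zero set. The bit complexity is almost
quadratic in the number of paths of a critical point homotopy, whatever the singularities
and multiplicities. For fixed $N$ it is $O\big((d^{2N-1}(d+\tau))^{1+\eps}\big)$ for a
bounded number of equations. When $\tau\geq d$, this is almost linear in the worst-case
size of the usual univariate description of such points. The method also handles
inequalities. Its main step is a $p$-adic endgame, which lifts a short initial piece of
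each homotopy path in place of its singular endpoint.
\end{abstract}

\section{Introduction}

A finite set meeting every connected component of a real algebraic set settles whether the
set is empty, and most algorithms of real algebraic geometry begin by computing one.
Seidenberg \cite{Seidenberg} obtained such points as critical points of a distance
function. For degree $d$ and $N$ variables, this idea leads to algorithms of cost $d^{O(N)}$
\cite{BPR,GV,Renegar}. Rouillier, Roy, and Safey El Din \cite{RRS} treat singular
hypersurfaces by an infinitesimal deformation, and Hauenstein \cite{Hauenstein} turned that
deformation into a homotopy whose endpoints include the desired points. The number of paths
is at most a B\'ezout number $D$, which has order $d^N$ for fixed $N$. An endpoint can have
multiplicity comparable to $D$. In \cite{Hauenstein} such endpoints are left to numerical
endgames (see \cite{CHW,MSW92}), and no complexity bound is given. For small coefficients,
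an exact description of all endpoints takes about $D^2$ bits. We ask whether it can be
computed, and its real points identified, in about that much time.

Under regularity assumptions, the first half of this question is well understood. Safey El
Din and Schost \cite{SS} compute the nonsingular solutions of a square system with bit
complexity quadratic in $D$, multiplied by the cost of evaluating the system; see also
\cite{GM}. For sufficiently generic square systems, van der Hoeven and Lecerf \cite{HL}
essentially remove the evaluation factor. Elliott, Giesbrecht, Gillot, Safey El Din, and
Schost \cite{EGGSS} sample smooth complete intersections in about
$\binom{N+d}{d}D^2(d+\tau)$ bit operations, which is $d^{3N}(d+\tau)$ for fixed $N$. The
recent bound of \cite{BGS} for one inequation is essentially cubic in $D$. Isolating the
real points has a cubic cost in \cite{SS}.

For singular input, Jeronimo, Perrucci, and Sabia \cite{JPS} need a number of
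\emph{arithmetic} operations quadratic in $D$, again multiplied by the evaluation cost.
They compute the whole deformation curve, which has about $D^2$ coefficients of about $D$
bits each. Lecerf's Newton iteration for multiple roots \cite{Lecerf} has an overhead that
grows with the multiplicity. We know of no earlier bit complexity bound below cubic for
arbitrary real algebraic sets.

We obtain the exponent $2+\eps$ for the whole problem, with no assumption on the input
(Theorem~\ref{thm:Main}). For fixed $N$ and a bounded number of equations, the cost is
$$O\big((d^{2N-1}(d+\tau))^{1+\eps}\big).$$
This improves on \cite{EGGSS} even in the smooth case, and Section~\ref{Ex:Size} shows that
it is almost optimal for the standard output format. At the other extreme, the existence of
a real solution of any system of quadratic equations is decided in time $(9+\eps)^N$,
up to a factor polynomial in the input length.

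The proof rests on one observation. In suitable coordinates, the inverse Jacobian along
each convergent path of the homotopy of \cite{Hauenstein} has a pole of order at most one
at $t=0$, regardless of the multiplicity of the endpoint. Consequently a path truncated at
order $t^5$ can be lifted from a finite field by Newton's method, although its endpoint
alone cannot. Together the truncated paths have only about $D$ coefficients. The whole
curve is computed just once, modulo a small prime.

The rest of this section fixes the conventions and states the results that we quote.
Section~\ref{Sec:Real} contains the main theorem and its proof, and
Section~\ref{Sec:Examples} gives examples.

\subsection{Parametrizations and cost}

Polynomials are given by dense lists of coefficients, and $\|F\|_1$ is the sum of the
absolute values of the coefficients of $F$. We count bit operations on a random access
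machine. The input has $n$ polynomials, and $0<\eps<1$ is fixed. The symbol $\tO$ hides a
polynomial in $N$ and $\log(nd\tau)$, which in running times may depend on $\eps$. Since
$\eps$ is arbitrary, we write $\eps$ for an absolute constant multiple of $\eps$ in
exponents. The real zero set of a system $f$ is $\Var_\bR(f)$.

Finite sets are described by rational univariate representations \cite{Rouillier}.

\begin{definition}\label{def:Param}
A \emph{parametrization} of a finite set $X\subset\bC^N$ consists of an integer linear form
$\ell$ that is injective on $X$ and of $Q,W_0,\dots,W_N\in\bZ[T]$ with the following
properties. The polynomial $Q$ is squarefree, its set of roots is $\ell(X)$, and the point
of $X$ with $\ell=\theta$ is $(W_1(\theta),\dots,W_N(\theta))/W_0(\theta)$. The points of
$X\cap\bR^N$ correspond to the real roots of $Q$. A \emph{real parametrization} includes an
isolating interval for each of these roots.
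\end{definition}

\subsection{Puiseux series}

For a nonzero Laurent series $v$ in $t^{1/e}$, let $\ord v$ be the least exponent of $t$
that occurs, and let $\low v$ be its coefficient. The order of a vector is the least order
of an entry. We call $v$ \emph{bounded} if $\ord v\geq0$, and then $v(0)$ is its constant
term.

Two elementary facts are used repeatedly. A derivation of the coefficient ring acts on
series coefficient by coefficient, and it never lowers the order. If the coefficient ring
is a domain, then $v$ is a unit exactly when $\low v$ is a unit. Hence the order of a unit
is preserved when the coefficients are mapped to a nonzero ring.

We also use Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA}.
\begin{description}
\item[(F1)] Let $\sA$ be a complete regular local ring of characteristic zero whose residue
field is algebraically closed of characteristic $p>D$. A monic polynomial of degree $D$
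over $\sA[[t]][1/t]$ with invertible discriminant splits into linear factors over
$\sA[[t^{1/D!}]][1/t]$.
\end{description}

\subsection{Resultants}

Let $d\geq2$, $1\leq k\leq N$, and $m=N+k$. Consider polynomials $g_0,\dots,g_m$ in
$(x,\mu)\in\bC^N\times\bC^k$. Their bidegrees are at most $(d,1)$ for $g_0$, at most
$(d,0)$ for $g_1,\dots,g_k$, and at most $(d-1,1)$ for the other $N$.
\begin{description}
\item[(F2)] There is an integer polynomial $\Res$ in the coefficients of the $g_i$ that
vanishes exactly when their bihomogenizations have a common zero in $\bP^N\times\bP^k$. It
is homogeneous in the coefficients of $g_i$, and its degree $\delta_i$ in them is the
2-homogeneous B\'ezout number of the other polynomials \cite{GKZ,Sturmfels}. Its
coefficients are at most $\prod_iM_i^{\delta_i}$ in absolute value, where $M_i$ is the
number of monomials allowed in $g_i$ \cite{Sombra}.
\end{description}
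Here $\delta_0$ is the coefficient of $a^Nb^k$ in $(da)^k((d-1)a+b)^N$, namely
\begin{equation}\label{eq:D}
D_k=\binom Nk d^k(d-1)^{N-k}.
\end{equation}
Replacing one factor by $da+b$ gives $\delta_i=D_k+D_{k-1}$ for $1\leq i\leq k$, and
$\delta_i\leq2D_k$ for $i>k$. Thus $\delta_i\leq(N+1)D_k$ for all $i$.

\subsection{Fast arithmetic}

We use freely the softly linear algorithms of \cite{GG} for products, division, evaluation
and interpolation in one variable, Hensel lifting, and rational reconstruction. From the
same source we take randomized gcds in $\bZ[T]$, which are softly linear when the bit size
is at least the degree, and factorization in degree $r$ over $\bF_q$ in an expected
$r^2\log q$ field operations, up to logarithmic factors. We need three further results.
\begin{description}
\item[(F3)] \cite{BGGKU} There is $b_0=b_0(\eps)$ such that, for $b\geq b_0$ and all $r$, a
polynomial over $\bF_q$ of degree less than $b$ in each of $r$ variables can be evaluated
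at $M$ points in $(b^r+M)^{1+\eps}(rb\log q)^{O(1)}$ bit operations.
\item[(F4)] \cite[\S7]{KU} Let $\sB=(\bZ/p^K)[Y]/(g)$, where $g$ is monic of degree $r$ and
$p>r^2$ is prime. Let $a\in\sB$. The value at $a$ of a polynomial of degree less than $r$,
and the values of a linear form on $1,a,\dots,a^{r-1}$, can be computed in
$O((rK\log p)^{1+\eps})$ bit operations.
\item[(F5)] \cite{Pan}, \cite[Theorem~2]{MSW15} Let $g\in\bC[T]$ be monic of degree $r$
with all roots in the unit disk. Let $\Omega\geq r\log_2(r+1)$, and let the coefficients be
dyadic with $O(\Omega)$ bits. Numbers $\hat\alpha_i$ with
$\|g-\prod_i(T-\hat\alpha_i)\|_1\leq2^{-\Omega}\|g\|_1$ can be computed in time softly
linear in $r\Omega$. Division by $g$ and evaluation at $r$ points of the disk, for
polynomials of degree $O(r)$ and norm $2^{O(\Omega)}$, have the same cost for error
$2^{-\Omega}$ \cite{Kirrinnis,KS}.
\end{description}
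Feng and Nir \cite{FN} report that they could not verify parts of the running time analysis
in \cite{Pan}. We use (F5) only in Lemma~\ref{lem:Roots}, to isolate real roots and find
signs. The cost of computing the parametrizations does not depend on it.

\section{Real points on a singular set}\label{Sec:Real}

Weak inequalities cause no extra difficulty, so we work with them from the start.

\begin{assumption}\label{assume}
Let $N\geq2$, $d\geq2$, and $\tau\geq1$. The polynomials
$f_1,\dots,f_n\in\bZ[x_1,\dots,x_N]$ have degree at most $d$ and coefficients of absolute
value at most $2^\tau$.
\end{assumption}

For $A\subset\{1,\dots,n\}$, put $S_A=\{x\in\bR^N~|~f_i(x)\leq0\hbox{ for all }i\in A\}$.
With $D_k$ as in (\ref{eq:D}), put $h_k=D_k(d+\tau)/d$.

\begin{theorem}\label{thm:Main}
Under Assumption~\ref{assume}, a randomized algorithm computes, with probability at least
$3/4$, a list of real parametrizations whose real points meet every connected component of
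every $S_A$. It uses
$$\tO\Big(\sum_{k=1}^{\min(n,N)}\binom nk(D_kh_k)^{1+\eps}\Big)$$
bit operations. The signs of $f_1,\dots,f_n$ at all these points can be computed as well,
at the price of a further factor $nd^{1+\eps}$.
\end{theorem}

\begin{corollary}\label{cor:Main}
With probability at least $3/4$, one can compute
\begin{enumerate}
\item a finite subset of $\Var_\bR(f_1)$ meeting all of its connected components in
$\tO\big(((d-1)^{2N-1}(d+\tau))^{1+\eps}\big)$ bit operations;
\item a finite subset of $\Var_\bR(f_1,\dots,f_n)$ meeting all of its connected components
in $\tO\big(n\,((2d-1)^{2N-1}(d+\tau))^{1+\eps}\big)$ bit operations;
\item all sign vectors taken by $(f_1,\dots,f_n)$ on $\bR^N$ in
$2^{O(N)}\,\tO\big(n^{N+2}(d^{2N+2}(d+\tau))^{1+\eps}\big)$ bit operations.
\end{enumerate}
\end{corollary}

The list in the third item determines the truth of every existential sentence in the $f_i$.
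Both results are proved in Section~\ref{Sec:Alg}.

Fix $I\subset\{1,\dots,n\}$ with $k=|I|$ between $1$ and $N$. Write $m=N+k$, $D=D_k$, and
$h=h_k$. We have $h\geq\max(D,d+\tau)$ and $D\geq d(d-1)$. A polynomial of degree $d$ in $x$
has $\prod_{j=1}^N(1+d/j)=\tO(D)$ coefficients. In the variables $w=(x,\mu)\in\bC^m$, with
parameters $\zeta=(z_I,y)\in\bC^k\times\bC^N$, define
\begin{equation}\label{eq:H}
H^0(w,t)=\left[\begin{array}{c}(f_i(x)-tz_i)_{i\in I}\\[2pt]
t(x-y)+\sum_{i\in I}\mu_i\nabla f_i(x)\end{array}\right],
\qquad H=H^0+t^3\,\Gamma(w).
\end{equation}
The system $H^0$ is the homotopy of \cite{Hauenstein}, with the Fritz John multiplier of
$x-y$ set equal to $t$. The point of this choice is that
\begin{equation}\label{eq:dH}
\partial H^0/\partial\zeta=\partial H/\partial\zeta=-t\,\Id.
\end{equation}
The Jacobian matrices with respect to $w$ are denoted $J^0$ and $J$.

The term $t^3\Gamma$ places a start system at $t=\infty$. We take the linear product system
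used in \cite{SS}. Each of the first $k$ entries of $\Gamma$ is a product of $d$ forms
$x_1+ax_2+\dots+a^{N-1}x_N+a^N$. Each other entry is a product of $d-1$ such forms and one
form $\mu_1+a\mu_2+\dots+a^{k-1}\mu_k+a^k$, with the multipliers numbered from $1$ to $k$.
Every $a\in\{1,\dots,md\}$ is used once. At a point of $\bP^N\times\bP^k$, at most $N$ forms
of the first kind and $k$ of the second kind vanish. So at a zero of $\Gamma$ both bounds
are attained, and exactly one factor of each entry vanishes. It follows that $\Gamma$ has
exactly $D$ zeros, all affine, integral, and nonsingular. They remain distinct and
nonsingular modulo any prime $p>md$.

\begin{lemma}\label{lem:Count}
Let $\zeta$ have entries in a field of characteristic zero. Over an algebraically closed
field containing this field and the indeterminate $t$, the system $H=0$ has exactly $D$
solutions $w^{(1)},\dots,w^{(D)}$. Moreover $c=\Res(1,H)$ is nonzero, and
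\begin{equation}\label{eq:Poisson}
\Res(g,H)=c\prod_{i=1}^Dg(w^{(i)})
\end{equation}
for every $g$ of bidegree at most $(d,1)$.
\end{lemma}
\begin{proof}
Hensel's lemma for $t^{-3}H$ extends the zeros of $\Gamma$ to $D$ distinct solutions in
power series in $1/t$. The top coefficient of $c$ in $t$ is $\Res(1,\Gamma)$, which is
nonzero because $\Gamma$ has no zero at infinity. Thus $\Res(g,H)$ is a nonzero form of
degree $D$ in $g$. Each solution $w$ contributes a different linear factor $g(w)$, and both
claims follow.
\end{proof}

We expand these solutions as Puiseux series at $t=0$ and call them \emph{paths}. Let $E_I$
be the set of \emph{endpoints} $w(0)$ of the bounded paths, and let $\pi(x,\mu)=x$. Each
$f_i$ with $i\in I$ vanishes on $\pi(E_I)$.

One polynomial expresses all the genericity that the paths require. With indeterminates
$U=(U_0,\dots,U_m)$, put
$$u(w)=U_0+U_1w_1+\dots+U_mw_m,\qquad R=\Res(T-u,H)\in\bZ[\zeta,U,t,T].$$
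Let $R_0=\low R$, let $c_0$ be the leading coefficient of $R_0$ in $T$, and put
$$\Delta_I=c_0\cdot\low\big(c\cdot R|_{T=0}\cdot\Disc_TR\big)\in\bZ[\zeta,U].$$
Lemma~\ref{lem:Count} shows that $\Delta_I\neq0$. The entries of $H$ have norm
$2^{\tO(d+\tau)}$, so (F2) gives
\begin{equation}\label{eq:Sizes}
\deg R=\tO(D),\qquad\deg\Delta_I=\tO(D^2),\qquad\log\|\Delta_I\|_1=\tO(dDh).
\end{equation}

The next proposition is the analogue for $H$ of the main theorem of \cite{Hauenstein}.
Its first step, relaxing the constraints and passing to an active set, is standard
\cite{Basu,JPS}.

\begin{proposition}\label{prop:Real}
Let $z\in\bR^n$ have positive entries and let $y\in\bR^N$. Suppose that
$\Delta_I(z_I,y,U)$ is a nonzero polynomial in $U$ for every $I$. Then every connected
component $C$ of every $S_A$ contains $y$ or a point of some $\pi(E_I)$.
\end{proposition}
\begin{proof}
Suppose first that the entries of $(z,y)$ are algebraically independent over $\bQ$. Take a
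closed ball centered at $y$ whose interior meets $C$. Inside the ball, let $Z$ be a compact
semi-algebraic relative neighborhood of the part of $C$ in the ball, disjoint from
$S_A\setminus C$. For $t>0$, choose semi-algebraically a point $x(t)$ nearest to $y$ in
$$\{x\in Z~|~f_i(x)\leq tz_i\hbox{ for all }i\in A\}.$$
For small $t$, it is given by a bounded real Puiseux series. The limit $x(0)$ is a point of
$C$ nearest to $y$, so it lies in the interior of $Z$. The set $I$ of active constraints at
$x(t)$ is constant for small $t$. If $I$ is empty, then $x(t)=y$ and so $y\in C$.

Let $I$ be nonempty. By Sard's theorem, the critical values of $(f_i)_{i\in I}$ lie in a
hypersurface defined over $\bQ$. It does not contain $z_I$, and hence it contains $tz_I$
for only finitely many $t$. The active gradients are therefore independent for small $t$.
So $|I|\leq N$, and Lagrange's rule gives a Puiseux solution $w=(x,\mu)$ of $H^0=0$.

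Extend each derivation $\partial/\partial\zeta_j$ from $\bQ(\zeta)$ to $\bR$, and apply it
to $H^0(w,t)=0$. By (\ref{eq:dH}), the matrix $B=\partial w/\partial\zeta$ satisfies
$J^0B=t\,\Id$. In particular, $\nabla f_i\cdot\partial x/\partial z_j$ is $t$ for $i=j$ and
$0$ otherwise. The dot product of the second block of $H^0$ with $\partial x/\partial z_j$
now gives
$$\mu_j=-(x-y)\cdot\partial x/\partial z_j.$$
Thus $\mu$ is bounded, and therefore so is $B$. Write
$$H(w+t^2\delta,t)=t^2J^0\delta+t^3\Gamma(w)+t^4P(\delta),$$
where $P$ is a polynomial map with bounded coefficients. After multiplication by $t^{-3}B$,
the vanishing of this expression reads $\delta=-B\Gamma(w)-tBP(\delta)$. This equation has a
bounded solution, found by $t$-adic iteration. Hence $w(0)\in E_I$.

In general, approximate $(z,y)$ by a sequence of algebraically independent parameters with
positive $z$. If infinitely many of their $y$-parts lie in $C$, then $y\in C$. Otherwise,
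along a subsequence with fixed $I$, we have parameters $\zeta^\nu\to\zeta=(z_I,y)$ and
endpoints $w^\nu$ at $\zeta^\nu$ with $\pi(w^\nu)\in C$. Dividing $R$ by $t^{\ord R}$ and
letting $t\to0$ along the path shows that $R_0(\zeta^\nu,U,u(w^\nu))=0$ for all $U$.
Since $c_0(\zeta,U)\neq0$ for generic $U$, the sequence $u(w^\nu)$ is bounded for generic
$U$. So the $w^\nu$ have a limit point $w^*$. It satisfies $\pi(w^*)\in C$ and
$R_0(\zeta,U,u(w^*))\equiv0$.

Being nonzero, $R_0(\zeta,U,T)$ is the lowest coefficient of $R(\zeta,U,t,T)$. By
(\ref{eq:Poisson}) it is the product of a nonzero polynomial in $U$ and the factors
$T-u(w(0))$ of the bounded paths. Therefore $w^*\in E_I$.
\end{proof}

\subsection{Paths modulo a prime}

Until Section~\ref{Sec:Alg}, fix integer vectors $\zeta^0,U^0$ and a prime $p$, all with
$\tO(1)$ bits, such that
\begin{equation}\label{eq:Good}
p>\max(D^2,md)\qquad\hbox{and}\qquad p\nmid\Delta_I(\zeta^0,U^0).
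\end{equation}
Let $\Lambda$ be the ring of Witt vectors of $\overline\bF_p$, and put
$\sO=\Lambda[[t^{1/D!}]]$. A bar denotes reduction modulo $p$. The paths at $\zeta^0$ have
algebraic coefficients, which we embed in an algebraic closure of $\Lambda[1/p]$. Outside
the next proof, $u$ is specialized at $U^0$.

The following lemma is the key to the algorithm. Condition (\ref{eq:Good}) is a good
reduction criterion of the kind studied in \cite{PR}. What matters here is that
Items~\ref{it:Pole} and~\ref{it:Sep} do not depend on multiplicities.

\begin{lemma}\label{lem:Key}
The paths at $\zeta^0$ have entries in $\sO[1/t]$, and the following hold.
\begin{enumerate}
\item\label{it:Ord} Every path satisfies $\ord u(\bar w)\leq\min(0,\ord\bar w)$. It is
bounded if and only if $\ord u(\bar w)=0$.
\item\label{it:Pole} On a bounded path, $tJ^{-1}$ has entries in $\sO$.
\item\label{it:Sep} Distinct bounded paths $w,w'$ satisfy
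$\ord\big(u(\bar w)-u(\bar w')\big)\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Keep $\zeta$ and $U$ as indeterminates, and put
$$\sA=\Lambda[[\zeta-\zeta^0,U-U^0]],\qquad\sL=\sA[[t^{1/D!}]][1/t].$$
By (\ref{eq:Good}), $\Delta_I$ is a unit of $\sA$. Hence $c$, $R|_{T=0}$, and $\Disc_TR$ are
units of $\sA[[t]][1/t]$. By (F1), the roots $u_i=u(w^{(i)})$ of $R$ lie in $\sL$. Each
$u_i$ is a unit of $\sL$, and so is each difference $u_i-u_l$ with $i\neq l$.

Differentiating (\ref{eq:Poisson}) gives
$\partial R/\partial U_j=-w^{(i)}_j\,\partial R/\partial T$ at $T=u_i$, where
$w^{(i)}_0=1$. Comparing this with the derivative of the identity $R(u_i)=0$ in $\sL$, we
obtain
\begin{equation}\label{eq:du}
w^{(i)}_j=\partial u_i/\partial U_j\qquad(0\leq j\leq m).
\end{equation}
So $w^{(i)}\in\sL^m$ and $\ord u_i=\min(0,\ord w^{(i)})$.

Let $w=w^{(i)}$ be bounded. By (\ref{eq:dH}), the bounded matrix
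$B=\partial w/\partial\zeta$ satisfies $JB=t\,\Id$. Let $w+\delta=w^{(l)}$ be another
bounded solution. Taylor's formula shows that $\ord(J\delta)\geq2\ord\delta$. Multiplying
by $B$ gives $1+\ord\delta\geq2\ord\delta$, so $\ord\delta\leq1$. By (\ref{eq:du}),
$\ord(u_l-u_i)\leq\ord\delta\leq1$.

Now specialize along $\sA\to\Lambda\to\overline\bF_p$. The units $u_i$ and $u_i-u_l$ keep
their orders, and no order decreases. In particular, the $D$ solutions stay distinct, so
they give all paths at $\zeta^0$. The three items follow.
\end{proof}

\subsection{Evaluation}

We must evaluate dense polynomials without paying one ring operation for each monomial.
The next lemma follows the approach of Kedlaya and Umans \cite{KU}, which was brought to
polynomial system solving in \cite{HL}. We apply it to binary digits.

\begin{lemma}\label{lem:Eval}
Let $g\in\bZ[X_1,\dots,X_r]$ have degree less than $b$ in each variable, where $b\geq b_0$,
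and coefficients less than $2^\beta$ in absolute value. Let $a_1,a_2,\dots$ be finitely many
points of $\bZ[\frac12][Y_1,Y_2]^r$. Suppose that the entries of $a_i$ have degrees less
than $l_i$ and $l_i'$, and coefficients with at most $P_i\geq\beta$ binary digits on each
side of the point. Then all $g(a_i)$ can be computed exactly in expected time
$$(rb)^{O(1)}\,O\Big(\big(b^r\beta+\textstyle\sum_il_il_i'P_i\big)^{1+\eps}\Big),$$
where the exponent $O(1)$ is absolute.
\end{lemma}
\begin{proof}
Let $\nu=\lceil\log_b\beta\rceil$ and $r'=r+\nu$. Write the coefficients of $g$ in binary
and the positions of their digits in base $b$. This gives
$$g(X)=g^*(X,2,2^b,\dots,2^{b^{\nu-1}}),$$
where $g^*$ has coefficients in $\{0,\pm1\}$ and degree less than $b$ in each of $r'$
variables. Note that $b^{r'}\leq b^{r+1}\beta$.

Expand all $r'$ arguments in binary and replace $2$ by a variable $Y_0$. The value of $g^*$
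at the $i$th point becomes a Laurent polynomial in $Y_0,Y_1,Y_2$. Its exponents lie in a box
with $O((r'b)^3l_il_i'P_i)$ points, and its coefficients are at most
$b^{r'}(2l_il_i'P_i)^{r'b}$ in absolute value. Find a prime $q$, of the least possible bit
size up to a constant factor, that exceeds twice each of these bounds.

For each $i$, evaluate the arguments on a grid in $(\bF_q^*)^3$ with the shape of the box.
Apply (F3) to $g^*$ at the resulting points for all $i$ together. Then interpolate on each
grid, lift the coefficients to $\bZ$, and set $Y_0=2$.
\end{proof}

\begin{corollary}\label{cor:Eval}
Let $g\in\bZ[x]$ have degree at most $d$ and coefficients of $\tO(d+\tau)$ bits. Consider
rings $\sB_i=(\bZ/p^K)[Y,s]/(g_i(Y),s^{l_i})$, with $g_i$ monic, whose ranks over
$\bZ/p^K$ add up to at most $\rho$, where $\rho\geq D$. Then $g$ can be evaluated at one
point of each $\sB_i^N$ in expected time $\tO((\rho K)^{1+\eps}+Dh)$. The same holds for
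$H$ and $J$.
\end{corollary}
\begin{proof}
Reduce $g$ modulo $p^K$. If $d$ is bounded in terms of $\eps$, the number of monomials is
polynomial in $N$ and we evaluate directly. Otherwise put $j=\lceil1/\eps\rceil$ and
$b=\lceil(d+1)^{1/j}\rceil$. For large $d$ we have $b\geq b_0$, $b\leq2D^\eps$, and
$b^{Nj}\leq(d-1)^{N(1+\eps)}\leq D^{1+\eps}$. Regard $g$ as a polynomial of degree less than
$b$ in each of the $Nj$ powers $x_\nu^{b^l}$ with $0\leq l<j$. Compute these powers in
$\sB_i$, lift them to $\bZ[Y,s]$, apply Lemma~\ref{lem:Eval}, and reduce.

The entries of $H$ and $J$ are obtained by $\tO(1)$ ring operations from $\tO(1)$
polynomials of this kind. They are the $f_i$, the $x$-parts of the entries of $\Gamma$, and
their derivatives. Expanding $\Gamma$ costs $\tO(d^2D)\leq\tO(Dh)$.
\end{proof}

\subsection{A $p$-adic endgame}

An \emph{arc} consists of a finite field $\bK=\bF_p[Y]/(g)$, an integer $e\geq1$, an element
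$\gamma\in\bK^*$, and a vector $\bar w\in\bK[[s]]^m$ with $H(\bar w,\gamma s^e)=0$. It
\emph{represents} $e[\bK:\bF_p]$ Puiseux solutions, one for each embedding of $\bK$ in
$\overline\bF_p$ and each root $s$ of $\gamma s^e=t$.

We find the arcs by Duval's rational Newton--Puiseux algorithm \cite{Duval}, combined with
Hensel factorization as in \cite{PW}. The coordinates are carried along by varying the
linear form to first order, a device of Kronecker (see \cite{GLS}). Item~\ref{it:Sep} of
Lemma~\ref{lem:Key} makes the total cost almost quadratic.

\begin{lemma}\label{lem:Arcs}
In expected time $\tO((Dh)^{1+\eps})$ one can compute, modulo $t^5$, a list of arcs that
represents the reduction of each bounded path exactly once, and nothing else.
\end{lemma}
\begin{proof}
Let $\eta=(\eta_1,\dots,\eta_m)$ be variables with all products $\eta_i\eta_j$ equal to
zero. Write $\bar u_i=u(\bar w^{(i)})$.

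\emph{The curve.} The product $\prod_{i=1}^D(T-\bar u_i-\eta\cdot\bar w^{(i)})$ is the
reduction of $R/c$ at $\zeta=\zeta^0$ and $U=U^0+(0,\eta)$. By (\ref{eq:Sizes}), its
coefficients are rational functions of $t$ of degree $\tO(D)$. The solutions in powers of
$1/t$ that start at the zeros of $\Gamma$ are $p$-integral, so by (\ref{eq:Poisson}) their
reductions give the same product. Compute them in $\bF_p[[1/t]]$ to order $\tO(D)$ by
Newton's method, form the product, and recover the rational functions. By
Corollary~\ref{cor:Eval} this costs $\tO(D^{2+\eps}+Dh)$.

Expand the product at $t=0$ and divide by the power of $t$ that makes its order zero. By
Item~\ref{it:Ord} of Lemma~\ref{lem:Key}, this turns the factor of each unbounded path into
a bounded polynomial congruent to a nonzero constant. Hensel's lemma therefore extracts the
product over the bounded paths. We compute it modulo $t^{7D}$ in time $\tO(D^2)$.

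\emph{The recursion.} A state consists of a field $\bK$, a relation $t=\gamma s^e$, an
integer $a\geq0$, and a polynomial
$$\Phi=\prod_{i=1}^r(T-v_i-\eta\cdot\bar w^{(i)})\in\bK[\eta][[s]][T],
\qquad\hbox{known modulo }s^{(7e-a)r}.$$
Here the $v_i$ are bounded, and $\bar u_i=P(s)+\kappa s^av_i$ with $P\in\bK[s]$ and
$\kappa\in\bK^*$ independent of $i$. With its conjugates, the state accounts for
$er[\bK:\bF_p]$ paths, so $r\leq D/e$. We start with $\bK=\bF_p$, $e=\gamma=1$, and $a=0$.

Suppose that $r\geq2$. Then $a\leq e$ by Item~\ref{it:Sep} of Lemma~\ref{lem:Key}. The
Newton polygon of $\Phi$ modulo $s^r$ determines the orders in $s$ of those $v_i$ whose
order is less than one, and their leading coefficients. We form the following successors.
\begin{itemize}
\item[(i)] If some $v_i$ has order at least one in $s$, put $j=e'=1$ and $\tilde s=s$.
Substitute $T\to sT$ and $\eta\to s\eta$.
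\item[(ii)] Consider each order $j/e'<1$ that occurs, in lowest terms. For each conjugacy
class over $\bK$ of leading coefficients $\xi$ of the corresponding $v_i^{e'}$, pass to
$\bK(\xi)$. Choose integers with $\alpha e'-\beta j=1$, and substitute
$$s=\xi^\beta\tilde s^{\,e'},\qquad T\to\tilde s^{\,j}(\xi^\alpha+T),\qquad
\eta\to\tilde s^{\,j}\eta.$$
\end{itemize}
In both cases, divide by $\tilde s^{\,l}$, where
$l=\sum_i\min(j,\ord_{\tilde s}v_i)\leq jr$. Each linear factor becomes bounded with nonzero
reduction. Let $\tilde\Phi$ be the monic Hensel factor that lifts the whole reduction in
case (i), and the largest power of $T$ dividing it in case (ii). In case (i) it collects
the roots of order at least one. In case (ii) it collects those with
$v_i=\xi^\alpha\tilde s^{\,j}+\cdots$. Every root with the given $j/e'$ and $\xi$ is of this
form for exactly one of the $e'$ choices of $\tilde s$. Thus the successors partition the
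paths of the state.

The new state has $\tilde e=ee'$ and $\tilde a=ae'+j\leq2\tilde e$. Before the Hensel step,
the available precision in $\tilde s$ is at least
$$e'(7e-a)r-jr=(7\tilde e-\tilde a)r.$$
This suffices because $\tilde r=\deg\tilde\Phi\leq r$. When $r=1$ we stop. The coefficient
of $\eta$ then gives an arc modulo $s^{7e-a}$, and hence modulo $t^5$.

\emph{The cost.} We compute each successor directly at the precision
$(7\tilde e-\tilde a)\tilde r$. This takes $\tO(r\tilde e\tilde r)$ operations in its field
$\tilde\bK$, including conversions from $\bK$, which are done by (F4). The successor
accounts for $\tilde e\tilde r[\tilde\bK:\bF_p]$ paths. So the cost for each path is
$\tO(rD^\eps)\leq\tO(D^{1+\eps}/e)$. Factoring the edge polynomials costs
$\tO(r^2[\bK:\bF_p]^2)$, which is within the same bound for each path. When the field grows,
a new primitive element costs $\tO([\tilde\bK:\bF_p]^2)$. This is $\tO(D)$ for each path,
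and it happens to a path at most $\log_2D$ times.

Along one path, $e$ takes at most $1+\log_2D$ values. While $e$ is constant, every step is
of type (i), which raises $a$, or of type (ii) with $j=0$. Two steps of the latter kind are
never consecutive, since all $v_i$ have positive order after a step of type (ii). As
$a\leq e$, there are $O(e)$ steps for each value of $e$. The recursion therefore costs
$\tO(D^{1+\eps})$ for each path, and $\tO(D^{2+\eps})$ in all.
\end{proof}

Let $\ell$ be a linear form in $x$ with integer coefficients of $\tO(1)$ bits. Let $\psi$ be
one of the $x_j$, with $d_\psi=1$, or one of the $f_j$, with $d_\psi=d$. For a single
variable $\eta$, define
\begin{equation}\label{eq:Chi}
F=\prod_{\rm bounded\ paths}\big(T-\ell(x(0))-\eta\,\psi(x(0))\big)
\equiv\chi(T)-\eta\,\chi_\psi(T)\pmod{\eta^2}.
\end{equation}

\begin{lemma}\label{lem:Lift}
The polynomials $\chi$ and $\chi_\psi$ have rational coefficients, with numerators and a
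common denominator of $\tO(d_\psi h)$ bits. From the arcs of Lemma~\ref{lem:Arcs}, they can
be computed in expected time $\tO((d_\psi Dh)^{1+\eps})$.
\end{lemma}
\begin{proof}
\emph{The height.} Galois conjugation permutes the bounded paths, so $F$ has rational
coefficients. Put $g=(T-\ell-\eta\psi)^{d/d_\psi}$, which has degree at most $d$ in $x$. By
(F2), $\low\Res(g,H)$ is a nonzero integer polynomial of norm $2^{\tO(dh)}$. By
(\ref{eq:Poisson}), it is divisible by $F^{d/d_\psi}$. The Mahler measure is multiplicative,
is at most the norm, and is at least one on nonzero integer polynomials. Hence the primitive
integer multiple of $F$ has Mahler measure $2^{\tO(d_\psi h)}$. Its coefficients exceed this
by a factor of at most $4^D$. It is therefore enough to compute $\chi$ and $\chi_\psi$
modulo $p^K$ for some $K=\tO(d_\psi h)$, and to use rational reconstruction.

\emph{The lifting.} For each arc, lift $\bK$ to an unramified extension $\sW$ of $\bZ_p$,
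lift $\gamma$ to $\sW$, and put $t=\gamma s^e$. All computations take place in $\sW[[s]]$.
Each bounded path $w^*$ represented by the arc determines an embedding $\sW[[s]]\to\sO$,
and we analyze the computation in $\sO$. Put $J^*=J(w^*)$ and $B^*=t(J^*)^{-1}$. By
Item~\ref{it:Pole} of Lemma~\ref{lem:Key}, $B^*$ is integral. So $\det J^*$ divides $t^m$,
and it is a unit times a power of $t$ with exponent at most $m$.

Suppose that $w\equiv w^*\bmod(p^K,t^\nu)$ with $\nu\geq2$. Over $\sO/p^K$ we then have
$J(w)=J^*(\Id+t^{\nu-1}M)$ with $M$ integral. Hence $B(w)=tJ(w)^{-1}$ is integral, and
\begin{equation}\label{eq:B}
B(w)\equiv B^*\bmod(p^K,t^{\nu-1}).
\end{equation}
Also $\det J(w)$ is $\det J^*$ times a unit. So $B(w)$ modulo $t^5$ can be computed from
$J(w)$ modulo $t^{m+5}$, using a division-free adjugate and determinant \cite{Berkowitz}.

Now let $w\equiv w^*\bmod(p^K,t^5)$, as is the case for $K=1$ at the start. Write
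$w\equiv w^*+p^K\delta\bmod t^5$. Then $H(w)\equiv p^KJ^*\delta\bmod(p^{2K},t^5)$. If $B$ is
any lift of $B(w)$, then (\ref{eq:B}) gives
$$BH(w)\equiv tp^K\delta\bmod(p^{2K},t^4).$$
Therefore $w'=w-BH(w)/t$ is defined modulo $p^{2K}$, and
$w'\equiv w^*\bmod(p^{2K},t^3)$. This step doubles the precision in $p$ and loses two orders
in $t$.

A second step restores them. Over $\sO/p^{2K}$, write $w'=w^*+t^3\delta'$. Then
$H(w')\equiv t^3J(w')\delta'\bmod t^6$, and so
$$w'-B(w')H(w')/t\equiv w^*\bmod(p^{2K},t^5).$$

Each doubling uses $\tO(1)$ ring operations and a constant number of evaluations of $H$ and
$J$ in the rings $\sW[s]/(p^{2K},t^{m+5})$. Over all arcs, these rings have total rank at
most $(m+5)D$. By Corollary~\ref{cor:Eval}, reaching precision $p^K$ costs
$\tO((DK)^{1+\eps}+Dh)$.

\emph{The product.} Set $s=0$ and evaluate $\ell$ and $\psi$, using
Corollary~\ref{cor:Eval} again. Call the values $\ell_0,\psi_0\in\sW/p^K$. The arc
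contributes to $F$ the $e$th power of the norm of $T-\ell_0-\eta\psi_0$. Modulo $\eta^2$,
Newton's identities give this norm from $\Tr(\ell_0^{j+1})$ and $\Tr(\psi_0\ell_0^j)$ for
$0\leq j<[\bK:\bF_p]$. These traces are computed by (F4), and the required divisions are
possible because $p>D$. A product tree over the arcs finishes the computation.
\end{proof}

\subsection{Selecting the real points}

Applied directly, (F5) isolates the roots of an integer polynomial of degree $D$ and bit
size $\sigma\geq D$ in time about $D^2\sigma$ \cite{MSW15}. That would bring back the cubic
cost. It is classical that only few roots can require high precision. We exploit this by
keeping only the factor formed by those roots, and we refine that factor with
Lemma~\ref{lem:Eval}.

\begin{lemma}\label{lem:Roots}
Let $Q,W\in\bZ[T]$ have degree at most $D$ and coefficients of at most $\sigma\geq D$ bits,
with $Q$ squarefree. Let an integer $a$ of $\tO(1)$ bits be given, at distance at least $4$
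from every root of $Q$. Then isolating intervals for the real roots of $Q$, and the signs of
$W$ at these roots, can be computed in expected time $\tO((D\sigma)^{1+\eps})$.
\end{lemma}
\begin{proof}
Substitute $T\to a+1/T$ and clear denominators, using an even power of $T$ for $W$. The
roots of $Q$ are now nonzero and lie in $|T|\leq1/4$. Compute $V=Q/\gcd(Q,W)$. At each root
of $Q$, exactly one of $V$ and $W$ vanishes. Enlarge $\sigma$ by a factor $\tO(1)$ so that it
bounds $D\log_2(D+1)$ and the bit sizes of $Q,V,W$.

Write $X\lesssim Y$ for $X\leq2^{O(\sigma)}Y$, and let $\|\cdot\|$ be the maximum modulus on
the unit disk. If $G$ is monic of degree $O(D)$ with roots in $|T|\leq1/3$, then
\begin{equation}\label{eq:Rem}
\|F\bmod G\|\lesssim\|F\|\qquad\hbox{for every polynomial }F.
\end{equation}
Indeed, the remainder equals
$\frac1{2\pi i}\oint_{|v|=1}\frac{F(v)}{G(v)}\frac{G(v)-G(T)}{v-T}\,dv$. The quotient then
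satisfies the same bound.

Let $P$ be the monic multiple of $Q$. We work in stages $\Omega=C\sigma,2C\sigma,4C\sigma,
\dots$, where $C$ is a large absolute constant. At the start of a stage there is a monic
factorization $P=qr$ over $\bC$. The roots of $r$ have been dealt with, and
\begin{itemize}
\item[(a)] $\max(|q|,|r|)\geq2^{-\Omega}$ on the unit disk;
\item[(b)] $\deg q=O(D\sigma/\Omega)$;
\item[(c)] we know a monic $\tilde q$ of degree $\deg q$ with
$\|\tilde q-q\|\leq2^{-4\Omega}$.
\end{itemize}
Initially $q=P$ and $r=1$. By (b), there are $O(\log D)$ stages.

\emph{Refining $q$.} By (c), the set where $|\tilde q|\leq2^{1-2\Omega}$ lies in $|T|<1/3$.
Let $L=\{|\tilde q|\leq2^{-2\Omega}\}$. By (a) and (c), the roots of $P$ in $L$ are exactly
those of $q$. Put
$$g=\tilde q^{\,8}+2^{-\Omega}(P\bmod\tilde q^{\,8}).$$
By (\ref{eq:Rem}) and Rouch\'e's theorem, this monic polynomial has its roots in $|T|<1/2$.
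Apply (F5) to an approximation of $g$ to obtain a product $\hat g$ of linear factors with
$\|\hat g-g\|\leq2^{-16\Omega}$.

On the band $2^{-2\Omega}\leq|\tilde q|\leq2^{1-2\Omega}$, we have
$|\hat g-2^{-\Omega}P|\lesssim2^{-16\Omega}$, while (a) gives $|P|\gtrsim2^{-3\Omega}$. So
$\phi=2^\Omega\hat g/P$ satisfies $|\phi-1|\lesssim2^{-12\Omega}$ there. In particular,
$\hat g$ has no root in the band, and approximate evaluation of $\tilde q$ tells us which of
its roots lie in $L$. Let $\hat q$ be the monic polynomial with these roots. The argument
principle gives $\deg\hat q=\deg q$. Together with an integration by parts, it also gives
$$\log\frac{\hat q(T)}{q(T)}=\frac1{2\pi i}\oint_{\partial L}\frac{\log\phi(v)}{T-v}\,dv
\qquad(|T|=1).$$
The curve $\partial L$ is real algebraic of degree at most $2D$, so its length is $O(D)$ by
Crofton's formula. Hence $\|\hat q-q\|\lesssim2^{-12\Omega}$.

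\emph{Settling roots.} Evaluate $\hat q'$, $V$, and $W$ at the roots of $\hat q$, with error
at most $\rho=2^{-11\Omega}$. These roots lie in $L$, so $V$ and $W$ may be replaced by their
remainders modulo $\tilde q^{\,8}$. Call a root $\hat\alpha$ \emph{settled} if the computed
values of $|\hat q'|$ and $|V|+|W|$ are both at least $2^{-\Omega/2}$.

By Rouch\'e's theorem, a settled root is within $\rho$ of a unique root $\alpha$ of $q$.
All differences of roots have modulus less than one. So the distance from a root to the
other roots is at least the modulus of the derivative there, for $\hat q$ as well as for
$P$. Distinct settled roots therefore give distinct $\alpha$. By (a),
$|P'(\alpha)|=|q'(\alpha)r(\alpha)|\gtrsim2^{-3\Omega/2}$, which is much larger than $\rho$.
Thus $\alpha$ is real if and only if $|{\rm Im}\,\hat\alpha|\leq\rho$. In that case the
interval of radius $\rho$ about ${\rm Re}\,\hat\alpha$ isolates it. This interval avoids $0$
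because $|\alpha|\gtrsim1$, so it can be mapped back to the original variable. One of
$V(\alpha)$ and $W(\alpha)$ is zero and the other has modulus at least $2^{-1-\Omega/2}$, so
the computed values give the sign of $W(\alpha)$.

\emph{The next stage.} Write $q=q_1q_2$, where $q_2$ collects the roots just settled. We
continue with $P=q_1\cdot(q_2r)$ and $2\Omega$. The product of the settled factors of
$\hat q$ is within $\lesssim\rho$ of $q_2$. Dividing on the unit circle shows that the
product of the other factors is within $\lesssim\rho$ of $q_1$. This gives (c).

The polynomial $v=\sum_{q_2(\alpha)=0}q_2(T)/(q'(\alpha)(T-\alpha))$ satisfies
$vq_1+v^*q_2=1$ for some polynomial $v^*$, and $\|v\|,\|v^*\|\lesssim2^{\Omega/2}$. Hence
$\max(|q_1|,|q_2|)\gtrsim2^{-\Omega/2}$ on the disk. Where $|q_1|<2^{-2\Omega}$, we have
$|q|<2^{-\Omega}$, and so $|q_2r|\gtrsim2^{-3\Omega/2}$. This gives (a).

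If $|q'|$ and $|V|+|W|$ are both at least $2^{2-\Omega/2}$ at a root of $q$, then Rouch\'e's
theorem shows that this root is settled. Also $|P'|\leq|q'|$ at the roots of $q$. So at each
root of $q_1$, one of $|P'|$ and $|V|+|W|$ is less than $2^{2-\Omega/2}$. Both quantities are
$\lesssim1$ at every root of $P$. Their products over all roots are at least
$2^{-O(D\sigma)}$. Indeed, up to powers of leading coefficients, these products are the
absolute values of the nonzero integers $\Disc Q$ and $\Res(V,W)\Res(Q/V,V)$. This gives (b).

\emph{The cost.} By (b), operations in degree $O(\deg q)$ with $O(\Omega)$ bits take time
softly linear in $D\sigma$. It remains to find the remainders of $Q,V,W$ modulo
$\tilde q^{\,8}$ to $O(\Omega)$ bits. We treat $Q$. Put $j=\lceil1/\eps\rceil$ and
$b=\max(b_0,\lceil(D+2)^{1/j}\rceil)$, and write
$$Q(T)=Q^*(T,T^b,\dots,T^{b^{j-1}})$$
with $Q^*$ of degree less than $b$ in each variable. Compute the remainders of the $j$
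powers to $O(jb\Omega)$ bits by repeated squaring. By (\ref{eq:Rem}), each of the
$O(\log D)$ modular multiplications loses $O(\sigma)$ bits. Evaluate $Q^*$ exactly at these
approximations by Lemma~\ref{lem:Eval}, with $Y_1=T$ and $Y_2$ standing for $\sqrt{-1}$.
Then reduce modulo $\tilde q^{\,8}$. These two steps magnify the error by at most
$2^{O(jb\sigma)}$. Since $b^j=O(D)$ and $\Omega\deg q=O(D\sigma)$, the cost is
$b^{O(1)}O((D\sigma)^{1+\eps})$, as required.
\end{proof}

\subsection{An algorithm}\label{Sec:Alg}

Below, $M=(nd\tau)^{C_0N}$ for a sufficiently large absolute constant $C_0$. For each $I$,
we use as many entries of $U^0$ as are needed.

\begin{description}
\item[Procedure Sample$(f)$]
\item[Input] Polynomials $f_1,\dots,f_n$ satisfying Assumption~\ref{assume}.
\item[Output] Real parametrizations as in Theorem~\ref{thm:Main}.
\item[Begin]\
\begin{enumerate}
\item Choose an integer $a$ and the entries of $z$, $y$, $U^0$, and $\ell$ uniformly from
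$\{1,\dots,M\}$. Choose a random prime $p$ between $M$ and $2M$.
\item For each $I\subset\{1,\dots,n\}$ with $1\leq|I|\leq N$, form the homotopy
(\ref{eq:H}) at $\zeta^0=(z_I,y)$ and do the following.
\begin{enumerate}
\item Compute its arcs modulo $(p,t^5)$ by Lemma~\ref{lem:Arcs}.
\item Compute $\chi,\chi_{x_1},\dots,\chi_{x_N}$ by Lemma~\ref{lem:Lift}.
\item With $G=\gcd(\chi,\chi')$, put $Q=\chi/G$, $W_0=\chi'/G$, and $W_j=\chi_{x_j}/G$.
Clear a common denominator.
\item Isolate the real roots of $Q$ by Lemma~\ref{lem:Roots}.
\end{enumerate}
\end{enumerate}
\item[Return] the point $y$ and all the real parametrizations.
\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We need three conditions for each $I$: that (\ref{eq:Good}) holds, that $\ell$ is injective
on $\pi(E_I)$, and that $a$ is at distance at least $4$ from $\ell(\pi(E_I))$. By
(\ref{eq:Sizes}) and the Schwartz--Zippel lemma, $\Delta_I(\zeta^0,U^0)$ vanishes with
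probability $\tO(D^2)/M$. Otherwise it has $\tO(dDh)$ prime divisors, while $p$ is drawn from
at least a constant times $M/\log M$ primes. The other two conditions fail with
probabilities at most $D^2/M$ and $8D/M$. There are at most $n^N$ sets $I$, and
$D\leq(2d)^N$. So for large $C_0$, all conditions hold together with probability at least
$9/10$. Assume that they do.

By (\ref{eq:Chi}),
$$\frac{\chi_\psi}{\chi}=\sum_{\rm bounded\ paths}\frac{\psi(x(0))}{T-\ell(x(0))},
\qquad\frac{\chi'}{\chi}=\sum_{\rm bounded\ paths}\frac1{T-\ell(x(0))}.$$
The poles are simple, so $G$ divides $\chi_\psi$. Comparing residues shows that the ratio of
$\chi_\psi/G$ to $\chi'/G$ at a root of $Q$ is the value of $\psi$ at the corresponding
point. Thus Step~2(c) gives a parametrization of $\pi(E_I)$.
Proposition~\ref{prop:Real} shows that the output meets every connected component.

By Lemma~\ref{lem:Lift} and Mignotte's bound for factors, the polynomials in Step~2(c) have
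bit size $\tO(h)$, and that step takes expected time $\tO(Dh)$. By Lemmas~\ref{lem:Arcs},
\ref{lem:Lift}, and~\ref{lem:Roots}, the other steps take expected time
$\tO((Dh)^{1+\eps})$. We sum over $I$, and we abort any run that exceeds ten times the
resulting bound. By Markov's inequality, the probability of success is still at least $3/4$.

For the signs of $f_j$, apply Lemma~\ref{lem:Lift} with $\psi=f_j$. Then apply
Lemma~\ref{lem:Roots} to $Q$ and a positive integer multiple of $\chi'\chi_\psi/G^2$, with
$\sigma=\tO(dh)$. The real roots found for different $j$ are matched by their order on the
line. At $y$ we evaluate directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}]
For the first item, apply the algorithm to $(f_1,-f_1)$, and note that $D_2\leq ND_1$. Every
output point other than $y$ is a zero of $f_1$. We keep $y$ only if $f_1(y)=0$.

For the second item, apply the first to $f_1^2+\dots+f_n^2$. Kronecker substitution computes
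this sum in time $\tO(n(2d+1)^N\tau)$, which is within the bound.

For the third item, add a variable $x_0$ and use the $4n+1$ polynomials $\pm f_i$,
$1\pm x_0f_i$, and $-x_0$, of degree at most $d+1$. The set where $(f_1,\dots,f_n)$ has a
given sign vector is the projection of one of their sets $S_A$. So every sign vector is taken
at an output point. In this case $D_k\leq(2d+2)^{N+1}$, which gives the bound.
\end{proof}

\section{Examples}\label{Sec:Examples}

\subsection{An endpoint of maximal multiplicity}

Let $f_i=x_i^d-x_{i+1}$ for $i<N$, let $f_N=x_N^d$, and take $I=\{1,\dots,N\}$. Then $D=d^N$,
and the origin is a zero of multiplicity $D$. For algebraically independent parameters, the
equations $f=tz$ give $\ord x_i=d^{-(N+1-i)}$. As in the proof of
Proposition~\ref{prop:Real}, each such solution agrees modulo $t^2$ with the $x$-part of a
bounded path of $H$. Hence all $D$ paths form one cycle, and $x_1$ tends to zero only like
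$t^{1/D}$. Even so, $tJ^{-1}$ stays bounded. Modulo $t^5$ the cycle is described by $5D$
coefficients for each coordinate, and these are the numbers that Lemma~\ref{lem:Lift} lifts.

\subsection{The size of the output}\label{Ex:Size}

We measure a parametrization in the usual way, by the product of its degree and its bit size.

\begin{proposition}\label{prop:Lower}
Let $d\geq3$. There is a system of $N$ equations satisfying Assumption~\ref{assume} that has
a real solution and the following property. Every parametrization of a set containing one of
its solutions has
$$\deg Q\geq d^N\qquad\hbox{and}\qquad\log_2\|Q\|_1\geq d^{N-1}(\tau-\log_2d).$$
\end{proposition}
\begin{proof}
Let $g=T^d-2^\tau T^{d-1}-2$, and consider $g(x_1)=0$ and $g(x_i)=x_{i-1}$ for
$2\leq i\leq N$. Since $g(0)<0$, there is a positive solution. The solutions correspond to
the roots $x_N$ of the $N$th iterate of $g$, which is Eisenstein at $2$. So the $d^N$
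solutions are conjugate over $\bQ$, and a parametrized set containing one of them contains
all. This gives the degree bound. It also shows that the coefficient of $x_N$ in $\ell$ is
nonzero.

Fix one of the $d^{N-1}$ values of $(x_1,\dots,x_{N-1})$. The $d$ values $r_i$ of $x_N$ have
sum $2^\tau$, and their second elementary symmetric function is zero. Hence
$\sum_{i<j}(r_i-r_j)^2=(d-1)4^\tau$. Two of them therefore differ by at least
$2^\tau\sqrt{2/d}$, and $|\ell|\geq2^\tau/d$ at one of these two solutions. Thus the Mahler
measure of $Q$, which is at most $\|Q\|_1$, is at least $(2^\tau/d)^{d^{N-1}}$.
\end{proof}

For $\tau\geq d$, the product of the two bounds has order $d^{2N-1}(d+\tau)$. For fixed $N$,
the second item of Corollary~\ref{cor:Main} matches this up to the exponent $1+\eps$.

\subsection{Quadratic systems}

Let $d=2$. The second item of Corollary~\ref{cor:Main} decides whether $n$ quadratic
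equations have a real solution, and samples all components, in
$\tO(n(9^N\tau)^{1+\eps})$ bit operations.

When $n$ is small it is better to use Theorem~\ref{thm:Main} directly, since
$D_k=2^k\binom Nk\leq2N^k$. For a fixed number $n$ of weak quadratic inequalities, the cost
is $N^{(2+\eps)n+O(1)}\tau^{1+\eps}$, where the $O(1)$ does not depend on $n$. Polynomial
time for fixed $n$ is due to Barvinok \cite{Barvinok}, and the bound $N^{O(n)}$ is due to
Grigoriev and Pasechnik \cite{GP}. Both are deterministic. The exponent $2n+O(1)$ was known
for the bit complexity of parametrizations in the smooth case \cite{EGGSS,SS}.

\section{Conclusion}

Singularities do not raise the exponent in the cost of sampling a real algebraic set. Along
the critical point homotopy, the inverse Jacobian has at most a simple pole. So a fixed
number of orders in $t$ is enough to lift each path from a finite field, and the endpoints
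can be found in time almost linear in their worst-case size.

The result has three limitations. The algorithm is Monte Carlo. It relies on (F3)--(F5),
whose constants are large, and we have not implemented it. Finally,
Proposition~\ref{prop:Lower} concerns the output format of Definition~\ref{def:Param}. It
does not exclude that the mere existence of a real solution can be decided in time
subquadratic in the B\'ezout number, and we leave that question open.

\end{document}
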